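\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\Sn}{\mathsf{S}_n}
\newcommand{\An}{\mathsf{A}_n}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{\underline}

\begin{document}
\title[Products of conjugacy classes]
{Products of conjugacy classes and Hurwitz type problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hurwitz's existence problem for three branch points asks when three
conjugacy classes of $\Sn$ contain elements with product $1$ which
generate a transitive group. The Riemann--Hurwitz formula gives a
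necessary condition. Zieve has conjectured that, outside a known
Euclidean family, it is sufficient unless the cycle lengths in one of
the classes have a common divisor.

We prove this up to a bounded number of cycles, in every degree and every
genus, including genus zero. There is an absolute constant $K$ such that
the condition is sufficient unless, in each of two of the classes, all
but fewer than $K$ of the cycle lengths have a common divisor. We also
show that a class with at most $n/4-O(1)$ cycles has square $\An$, which
is optimal up to the bounded term.

The proofs combine differential forms in characteristic $p$, patching of
$p$-adic covers, weighted plane trees and Vinogradov's theorem.

\bigskip

Contents:

1. Introduction

2. Differential forms in characteristic $p$

3. A gluing theorem

4. Genus zero, I: combinatorial constructions

5. Genus zero, II: sums of primes

6. Class squares
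\end{abstract}

\maketitle

\section{Introduction}

In 1891 Hurwitz \cite{Hu} asked which patterns of ramification occur for
maps from a compact Riemann surface to the sphere. For three branch
points this is a question about products of conjugacy classes in
symmetric groups, and in this form it also underlies the Waring problem
for alternating groups. Larsen and Shalev \cite{LS1} proved that
$w_1(\An)w_2(\An)=\An$, for non-trivial words $w_1,w_2$ and large $n$,
by finding a class of word values with few cycles and computing its
square. They drew attention to the difficulty of deciding in general
whether one class lies in the product of two others.

Let us fix some notation. For a partition $A$, write $|A|$ for the sum
and $\ell(A)$ for the number of its parts. A triple $(A\mid B\mid C)$ of
partitions of $n$ is \emph{realizable} if there are
$\alpha,\beta,\gamma\in\Sn$ of these cycle types which satisfy
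$\alpha\beta\gamma=1$ and generate a transitive group. Equivalently,
there is a connected cover of $\PP^1$ with these local degrees over three
points and no other ramification. The order of $A,B,C$ is immaterial. By
the Riemann--Hurwitz formula, a realizable triple satisfies
\begin{equation}\label{RH}
\ell(A)+\ell(B)+\ell(C)=n+2-2g\qquad\text{for some integer } g\ge0.
\end{equation}
A triple satisfying (\ref{RH}) is a \emph{datum} of degree $n$ and
genus $g$.

Edmonds, Kulkarni and Stong \cite{EKS} found non-realizable data in every
composite degree. The problem has been solved when one partition has one
part \cite{EKS} or two parts \cite{Pa,BP}, or has a single part greater
than $1$ \cite{Bo}, and by computer for $n\le31$ \cite{W}. Dona \cite{Do}
treated products of three classes having at most $\delta n$ cycles each,
for a small $\delta>0$. Recently Song, Wen and Zhang \cite{SWZ} proved
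the conjecture of \cite{EKS} that all data of prime degree are
realizable.

In composite degree the expected answer is a conjecture of Zieve (see
\cite{Pe,LSX}). It says that a datum is realizable if the parts of each
partition have greatest common divisor $1$, except in the Euclidean case
studied in \cite{PP}, where the reciprocals of the three least common
multiples add up to $1$. The conjecture is made for any number of branch
points, and is reduced to three in \cite{LSX}. The known exceptional data
are concentrated in genus zero, where one is asking for a rational
function with prescribed ramification.

Call a partition \emph{$K$-indivisible} if, for every $d\ge2$, at least
$K$ of its parts are not divisible by $d$. For instance, it suffices to
have $K$ parts equal to $1$, or $K$ parts of each of two coprime sizes.
Zieve's hypothesis is that all three partitions are $1$-indivisible. Our
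main result reaches his conclusion with an absolute constant in place
of $1$, and with no hypothesis on the third partition.

\begin{thm}\label{main}
There is an absolute constant $K$ with the following property. Let
$A,B,C$ be partitions of $n$, two of which are $K$-indivisible. Then
$(A\mid B\mid C)$ is realizable if and only if it satisfies
\textup{(\ref{RH})}.
\end{thm}

One indivisible partition would not be enough. A rational function
realizing $(3^m\mid 3^m\mid 2m-1,1^{m+1})$ would be the cube of a
function of degree $m$ with a point of local degree $2m-1$, which is
impossible for $m\ge2$. Nor can we take $K=1$, since three copies of
$(3,3,3,1)$ form a non-realizable datum \cite{PP}.

Theorem~\ref{main} applies to all but a very small proportion of the data
of genus zero.

\begin{cor}\label{most}
For all large $n$, the proportion of non-realizable data among the data
of degree $n$ and genus zero is at most $e^{-\sqrt n/12}$.
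\end{cor}

We do not prove Zieve's conjecture in its exact form, and we do not
compute $K$. We do obtain the exact form when two of the partitions have
few parts.

\begin{thm}\label{sparse}
Let $(A\mid B\mid C)$ be a datum of degree $n$ and genus zero with
$\ell(A)+\ell(B)\le 10^{-4}n$. If no integer $d\ge2$ divides all the
parts of both $A$ and $B$, then the datum is realizable.
\end{thm}

\begin{prob}
What is the least $K$ for which Theorem~\ref{main} holds for all large
$n$?
\end{prob}

The proof of Theorem~\ref{sparse} is elementary, but that of
Theorem~\ref{main} is not. We write $n=p+r$ with $p>r$ prime, and build
the required cover over the $p$-adic field $\C_p$. It consists of a part
of degree $p$, which reduces to the Frobenius map, and a tame part of
degree $r$. The wild part can accommodate any ramification that the tame
part leaves over (Theorem~\ref{glue}). In the principal case the tame
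part is itself assembled from covers of prime degree, by means of the
three primes theorem.

This method has definite sources. The shape of the degeneration comes
from the work of Raynaud \cite{Ra} and Wewers \cite{We} on three point
covers with bad reduction. Its application to Hurwitz's problem, in the
case $r=0$, is the idea of \cite{SWZ}. What we add is the tame part, and
a way of attaching it which need not raise the genus. The use of sums of
primes to pass from special degrees to all degrees goes back to
\cite{LS1}.

We now return to the question of \cite{LS1}: for which $\sigma\in\Sn$ is
$(\sigma^{\Sn})^2=\An$? Let $\cyc(\sigma)$ be the number of cycles of
$\sigma$, fixed points included. For large $n$ it suffices that
$\cyc(\sigma)\le n^{1/128}$ \cite{LS1}. This bound was raised to
$n^{1/4-\eps}$ in \cite{LS2}, to $n^{2/5-\eps}$ in \cite{KLS}, and to
$\delta n$ for some $\delta>0$ by Keller, Lifshitz, Marmor and Sheinfeld
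\cite{KLMS}. The gluing theorem locates the threshold up to a bounded
error.

\begin{thm}\label{squares}
There is an absolute constant $c_0$ such that $(\sigma^{\Sn})^2=\An$
whenever $\sigma\in\Sn$ and $\cyc(\sigma)\le n/4-c_0$.
\end{thm}

\begin{cor}\label{size}
Let $\eps>0$ and let $n$ be large. Every conjugacy class $\mathcal C$ of
$\An$ with $|\mathcal C|\ge|\An|^{3/4+\eps}$ satisfies
$\mathcal C^2\supseteq\An\setminus\{1\}$.
\end{cor}

By Bertram \cite{Be}, the square of the class of cycles of a given length
less than $\lfloor 3n/4\rfloor$ does not contain $\An\setminus\{1\}$.
Hence neither $1/4$ nor $3/4$ can be improved. The determination of this
exponent is posed as a problem in \cite{KLMS}.

The paper is arranged as follows. Section~2 constructs the differential
forms which govern the degeneration, and Section~3 proves the gluing
theorem. Section~4 contains the proof of Theorem~\ref{sparse}. These
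tools are combined in Section~5 to prove Theorem~\ref{main} and
Corollary~\ref{most}. Section~6 deals with class squares.

\bigskip

\section{Differential forms in characteristic $p$}

We use the Riemann existence theorem freely, both over $\C$ and over the
isomorphic field $\C_p$. We also use the usual dictionary with graphs
\cite{LZ}. The \emph{size} of a face of a connected bipartite plane graph
is half the length of its boundary walk. The black degrees, the white
degrees and the face sizes of such a graph form a realizable datum of
genus zero.

The first lemma is a special case of a criterion of Henrio \cite{He}.

\begin{lemma}\label{moment}
Let $a_1,\ldots,a_q$, $q\ge2$, be elements of an algebraically closed
field whose sum is zero and which have no non-empty proper subsum equal
to zero. Then there are distinct $x_1,\ldots,x_q$ and $c\ne0$ such that
\[
\sum_i\frac{a_i}{x-x_i}=\frac{c}{\prod_i(x-x_i)}.
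\]
\end{lemma}

\begin{proof}
Put $x_q=0$. The $q-2$ homogeneous equations $\sum_i a_ix_i^m=0$,
$1\le m\le q-2$, have a non-zero solution in the other $q-1$ unknowns.
Suppose the $x_i$ take exactly $d$ values, so $d\ge2$. If $d<q$, the
equations for $0\le m<d$ and Vandermonde's determinant show that the
$a_i$ belonging to any one value have sum zero, which is excluded. So the
$x_i$ are distinct. The left side is then non-zero and is $O(x^{-q})$ at
infinity.
\end{proof}

\begin{lemma}\label{central}
Let $p$ be a prime, and let $h_0,h_1,h_\infty\ge1$ and
$\mu_1,\ldots,\mu_t\ge2$, $t\ge0$, be integers with total sum $p-1$. Then
there are distinct $\lambda_i\in\Fb\setminus\{0,1\}$, a constant $c\ne0$
and $u\in\Fb[x,\prod_i(x-\lambda_i)^{-1}]$ such that
\[
x^{p-1}+u'(x)=c\,x^{p-1-h_0}(x-1)^{p-1-h_1}\prod_i(x-\lambda_i)^{-\mu_i}.
\]
\end{lemma}

\begin{proof}
We begin in characteristic zero. Join a black and a white vertex by $t+1$
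edges in the plane, and add pendant edges to bring their degrees up to
$p-h_0$ and $p-h_1$. The number of pendant edges is
$(p+h_\infty-1)+\sum(\mu_i-2)$, and each adds $1$ to the size of the face
in which it is placed. We can therefore make the face sizes
$p+h_\infty,\mu_1-1,\ldots,\mu_t-1$. This gives a rational function over
$\C_p$ with poles of these orders and two other critical points. In a
suitable coordinate its differential is a constant multiple of
\[
\eta=x^{p-1-h_0}(x-1)^{p-1-h_1}\prod_i(x-\lambda_i)^{-\mu_i}\,dx .
\]
All residues of $\eta$ vanish, and its order at infinity is
$-p-1-h_\infty$.

We claim that $0,1,\infty,\lambda_1,\ldots,\lambda_t$ have distinct
reductions. If not, choose a minimal closed disc which lies in a residue
class and contains $q\ge2$ of these points. At most one of them is among
$0,1,\infty$. In a M\"obius coordinate $z$ for which this is the unit
disc, the $q$ points have distinct reductions $z_j$. A multiple of $\eta$
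reduces to $\prod(z-z_j)^{m_j}dz$, where the $m_j$ are the corresponding
orders of $\eta$, and the residues at the points coming from the
$\lambda_i$ are zero. They remain zero if we multiply by a $p$th power
which is a unit at these points, because $\mu_i<p$. So if $z_j$ comes
from $b\in\{0,1,\infty\}$, we may change $m_j$ to $-h_b-1$. We obtain
\[
\omega=\prod_{j=1}^q(z-z_j)^{-n_j}dz,\qquad n_j\ge2,\qquad
M=\sum n_j<p .
\]
By the residue theorem all residues of $\omega$ vanish. Integrating its
partial fractions, we get $\omega=dv$, where $v$ has degree $M-q$ and
$v(\infty)=0$. But $\omega$ has order $M-2$ at infinity and $M<p$, so $v$
has a zero of order $M-1>M-q$ there. This contradiction proves the claim.

Now reduce $\eta$ to characteristic $p$. It has no residues, its finite
poles have order less than $p$, and its polynomial part has degree
$p-1+h_\infty<2p-1$. Hence it equals $(\kappa x^{p-1}+v')dx$, where $v$
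has poles of order at most $\mu_i-1$ at the $\lambda_i$ and at most
$p+h_\infty$ at infinity, and no others. It remains to show that
$\kappa\ne0$. Suppose $\kappa=0$. Adding a combination of $1$ and $x^p$
to $v$, we may assume $v(0)=v(1)=0$. Then the non-zero function $v$ has
at least
\[
(p-h_0)+(p-h_1)=p+1+h_\infty+\sum\mu_i
\]
zeros, which exceeds its number of poles.
\end{proof}

\bigskip

\section{A gluing theorem}

A \emph{piece} is a realizable datum in which at least one part has been
declared \emph{free}. We underline the free parts. The \emph{cost} of a
piece of genus $g'$ with $f$ free parts is $g'+f-1$. A family of pieces
\emph{fits} into $(A\mid B\mid C)$ if the non-free parts of their first
partitions together form a submultiset of $A$, and likewise for $B$
and $C$. No condition is imposed on the free parts.

\begin{thm}\label{glue}
Let $D$ be a datum of degree $p+r$ and genus $g$, where $p$ is a prime
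which is not a part of $D$, and $0\le r<p$. If $r=0$, assume $g=0$.
Suppose that a family of pieces of total degree $r$ and total cost at
most $g$ fits into $D$. Then $D$ is realizable.
\end{thm}

A datum of genus zero in which one partition has a single part is
realized by a plane tree (see \cite[Proposition 5.2]{EKS}). So the case
$r=0$ recovers the part of the theorem of \cite{SWZ} that we need later.

\begin{cor}\label{prime}
Every datum of prime degree and genus zero is realizable.
\end{cor}

We work with rigid analytic curves over $\C_p$, and all radii lie in
$|\C_p^\times|$. A \emph{circle} is an affinoid $|x|=R$, with supremum
norm $\|\cdot\|$. For functions on a circle, write $f\sim f_1$ if
$f=f_1(1+\eps)$ with $\|\eps\|<1$. An isomorphism $\phi$ of circles is
\emph{direct} if $\phi\sim ax$ for a constant $a$. For $p\nmid e$, the
\emph{Kummer cover} of degree $e$ is $y=x^e$. Since $1+\eps$ has an $e$th
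root, this cover is preserved by direct isomorphisms of the base.

Let $p\nmid h$ and $|p|<\delta<1$. We say that a map $y=f(x)$ from
$|x|=R$ to $|y|=R^p$ has \emph{type} $(h,\delta)$ if
\[
f\sim x^p,\qquad f'\sim c\,x^{p-h-1},\qquad |c|R^{-h}=\delta .
\]
The next lemma is a variant of the classification of wild covers of
annuli by Brezner and Temkin \cite{BT}.

\begin{lemma}\label{circle}
Any two maps of type $(h,\delta)$ are related by direct isomorphisms of
source and target.
\end{lemma}

\begin{proof}
Scaling $x$ by $\tau$ and $y$ by $\tau^p$ multiplies $c$ by $\tau^{-h}$.
So we may assume $R=1$, and that $c$ is any prescribed element of
absolute value $\delta$. Put $m=p-h$ and $a=c/m$. We transform $f$ into
$x^p+ax^m$.

The series $\theta\sim x$ form a complete group $\Gamma$ of automorphisms
of the unit circle, and $\|\theta^{-1}-x\|=\|\theta-x\|$. Separating the
exponents divisible by $p$, we write
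\begin{equation}\label{form}
f=\theta(x^p)+ax^m(1+\eps),\qquad \theta\in\Gamma,\quad\|\eps\|<1 .
\end{equation}
If $u,v$ map the circle to itself, then
$\|F(u)-F(v)\|\le\|F\|\,\|u-v\|$. Taking $F=\theta^{-1}-x$, we find
\[
\theta^{-1}\circ f=x^p+ax^m(1+\eps_1),\qquad
\|\eps_1\|\le\nu:=\max(\|\eps\|,\|\theta-x\|).
\]
Let $\phi=x+\sum\phi_ix^i$ be the inverse in $\Gamma$ of
$x(1+\eps_1)^{1/m}$. Then $\theta^{-1}\circ f\circ\phi=\phi^p+ax^m$, and
$\phi^p$ differs from $x^p+\sum\phi_i^px^{ip}$ by a series of norm at
most $|p|\nu$. So we have again the form (\ref{form}), with $\nu$
replaced by at most $\max(\nu^p,|p|\nu/\delta)$. On iteration $\nu$ tends
to zero, and the changes of coordinate converge in $\Gamma$.
\end{proof}

We shall also use a simple observation. Let $F\in\C_p(z)$ have Gauss
norm $1$, and suppose the expansion of its reduction at $0$ begins with
$\bar az^e$. Factoring $F$ into linear factors shows that
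\begin{equation}\label{near}
F\sim az^e\ \text{ on }|z|=\rho,\quad\text{for all $\rho<1$ close enough
to $1$.}
\end{equation}

We are ready to prove Theorem~\ref{glue}.

\begin{proof}
Associate the partitions $A,B,C$ of $D$ with the points $0,1,\infty$. Let
$g_1\le g$ be the total cost of the pieces.

\medskip
\noindent\emph{Step 1: zero sums.}
List the parts of $A$ not used by the pieces, together with the negatives
of the free parts in the first partitions of the pieces. The list has sum
$p$, no entry is divisible by $p$, and all subsums lie strictly between
$-p$ and $2p$. Divide it into minimal non-empty sublists with sum
divisible by $p$. Exactly one of these, the \emph{main list}, has sum
$p$. The others, the \emph{null lists}, have sum $0$. Each has at least
two entries. Do the same for $B$ and $C$.

Let the main lists have $h_0+1$, $h_1+1$ and $h_\infty+1$ entries. Let
$\mu_1,\ldots,\mu_t$ be the lengths of all the null lists, followed by
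$g-g_1$ copies of $2$. If the pieces have $f$ free and $N$ non-free parts
in all, then (\ref{RH}) gives $2g_1=r-N+f$. The three lists therefore
have
\[
(p+r+2-2g)-N+f=p+2-2(g-g_1)
\]
entries, and so $h_0+h_1+h_\infty+\sum\mu_i=p-1$.

Apply Lemma~\ref{central}. Lift the $\lambda_i$ to the valuation ring
$\mathcal O$ of $\C_p$, and $u$ to
$\mathcal O[x,\prod(x-\lambda_i)^{-1}]$, keeping the same names. Put
$\Sigma=\{0,1,\infty,\lambda_1,\ldots,\lambda_t\}$ and
$h_{\lambda_i}=p+\mu_i-1$. No $h_b$, $b\in\Sigma$, is divisible by $p$.

\medskip
\noindent\emph{Step 2: the tame part.}
This step is vacuous if $r=0$. Otherwise the pieces together give
permutations $\alpha,\beta,\gamma$ of $r$ points with product $1$, and
each orbit of the group they generate contains a free cycle.

Let $a_1,\ldots,a_\mu$ be a null list of $A$. By Lemma~\ref{moment} over
$\C$, there is a function $\prod(x-x_i)^{a_i}$ which has local degree
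$\mu-1$ at infinity and is otherwise unramified away from its zeros and
poles. Its monodromy lets us factor the restriction of $\alpha$ to the
free cycles occurring in this list. The first factor has as its cycle
lengths the positive entries of the list, the second is a
$(\mu-1)$-cycle, and together they act transitively on the points
concerned. We mark this $(\mu-1)$-cycle, which is a chosen fixed point if
$\mu=2$.

Do this for every null list, and add $g-g_1$ identity permutations, each
with one marked fixed point. We obtain permutations
$\alpha',\beta',\gamma',\tau_1,\ldots,\tau_t$ whose product in a suitable
order is $1$. Mark also the free cycles occurring in the main lists,
which are still cycles of $\alpha',\beta',\gamma'$. Let $X\to\PP^1$ be a
cover of degree $r$ over $\C_p$ with these monodromies at
$0,1,\infty,\lambda_1^p,\ldots,\lambda_t^p$. Marked cycles correspond to
marked points of $X$, and every component of $X$ contains one.

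As $r<p$, the monodromy group of $X$ has order prime to $p$. Consequently
$X$ is a disjoint union of Kummer covers over any closed disc of radius
less than $1$ about one of these $t+3$ points \cite[\S6.3]{Bk}.

\medskip
\noindent\emph{Step 3: the wild part.}
Consider the map $y=F(x)=x^p+pu(x)$. Near $b\in\Sigma$ we use the
coordinates $z=x-b$ and $y-b^p$, or $z=1/x$ and $1/y$ if $b=\infty$. In
these coordinates $F$ reduces to $z^p$. By Lemma~\ref{central}, its
derivative divided by $p$ reduces to a function of order $p-1-h_b$ at
$z=0$. By (\ref{near}), $F$ has type $(h_b,|p|\rho^{-h_b})$ on
$|z|=\rho$ for all $\rho<1$ close to $1$.

Fix such a $\rho$. Let $V$ be the complement in $\PP^1$ of the open discs
of radius $\rho$ about the points $b$, and let $W$ be the complement of
the open discs of radius $\rho^p$ about the points $b^p$. Then $F$ maps
$V$ into $W$, and maps thin annuli just outside $V$ out of $W$. So $V$ is
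a component of $F^{-1}(W)$, and $V\to W$ is finite. Its degree, read off
on a boundary circle, is $p$. It is \'etale, because $F'/p$ is a unit
outside the residue classes of $\Sigma$, and (\ref{near}) applies inside
them.

Thus $V\sqcup X|_W$ is a finite \'etale cover of $W$ of degree $p+r$.
Over the boundary circle at $b^p$ it consists of one map of type
$(h_b,|p|\rho^{-h_b})$ and one Kummer cover for each point of $X$ above
$b^p$.

\medskip
\noindent\emph{Step 4: the tails.}
Let $b\in\{0,1,\infty\}$ have main list $(a_i)$. Apply Lemma~\ref{moment}
over $\Fb$, lift the $x_i$ to $\mathcal O$, and put
$T_b=\prod(x-x_i)^{a_i}$. Then $T_b'/T_b=Q/\prod(x-x_i)$, where
$Q\in\mathcal O[x]$ reduces to a non-zero constant. Take $R>1$ so close
to $1$ that $Q$ has no zero in $|x|\le R$. The preimage under $T_b$ of
the disc $|y|\le R^p$ is the disc $|x|\le R$ with an open disc about each
pole removed. It is connected, and is ramified only over $0$, where the
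local degrees are the positive $a_i$. Over the boundary it consists of a
map of type $(h_b,R^{-h_b})$ and, for each $a_i<0$, a Kummer cover of
degree $-a_i$.

For $b=\lambda_i$ put $e=\mu_i-1$ and $T_b=x^p+x^{-e}$. For $R$ close to
$1$, the preimage of $|y|\le R^p$ is the annulus $R^{-p/e}\le|x|\le R$,
on which $T_b$ is \'etale. Over the boundary it consists of a map of type
$(h_b,R^{-h_b})$ and a Kummer cover of degree $e$.

In both cases the Kummer covers on the boundary match the marked points
of $X$ above $b^p$. For each unmarked point above $b^p$, add a disjoint
Kummer cover of the whole disc, of the corresponding degree. These
degrees are all $1$ when $b=\lambda_i$.

\medskip
\noindent\emph{Step 5: patching.}
Fix $b$, and write $h=h_b$ and $R'=\rho|p|^{-1/h}$. We have $R<R'$ if
$\rho$ and $R$ are close to $1$. The map $y=x^p+x^{p-h}$ is finite
\'etale from $R\le|x|\le R'$ onto $R^p\le|y|\le R'^p$. Its types at the
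two ends are $(h,R^{-h})$ and $(h,|p|\rho^{-h})$. Add a Kummer cover of
this annulus for each point of $X$ above $b^p$. By Lemma~\ref{circle} we
can glue the inner end of the resulting cover to the cover of Step~4, and
its outer end to the cover of Step~3, over direct isomorphisms of the
base circles.

Do this for all $b$. The canonical reductions of $W$, the annuli and the
discs fit together into a tree of projective lines. So the new base is a
smooth proper curve of genus zero, that is, $\PP^1$. By rigid GAGA, the
finite cover of it that we have built is algebraic (see \cite{FP,Lu}). It
is connected, since $V$ is joined to the connected cover $T_b$ for every
$b$, and each component of $X|_W$ is joined to one of these at a marked
point.

The cover is ramified only over the centres of the three discs belonging
to $0,1,\infty$. Over the first centre, the local degrees are the
positive entries of the main list and the lengths of the unmarked cycles
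of $\alpha'$. The latter are the positive entries of the null lists and
the non-free parts of the pieces. Altogether these are the parts of $A$.
The same holds for $B$ and $C$, so the cover realizes $D$.
\end{proof}

\bigskip

\section{Genus zero, I: combinatorial constructions}

In genus zero each piece in Theorem~\ref{glue} has just one free part, so
its degree is a subsum of two of the partitions. If two partitions have
few parts, suitable subsums need not exist. In this section we treat that
situation directly.

A \emph{weighted graph} is a connected bipartite plane graph with
positive integer weights on its edges. The \emph{degree} of a vertex is
the sum of the adjacent weights. Replacing an edge of weight $w$ by $w$
parallel edges creates only faces of size $1$. So, to realize a datum
$(A\mid B\mid C)$ of genus zero, it suffices to find a weighted graph
with black degrees $A$ and white degrees $B$ whose face sizes are the
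parts $e_1,\ldots,e_t\ge2$ of $C$. Writing $N=\ell(A)+\ell(B)$, we have
$\sum(e_i-1)=N-2$.

We add new edges, called \emph{chords}, inside faces. To
\emph{compensate} a chord of weight $w$ along a walk joining its ends, we
subtract $w$ from the first, third, \dots\ edges of the walk and add $w$
to the others. This restores all degrees.

\begin{lemma}\label{split}
A face of size $f$ can be cut by chords of weight $1$ into faces of any
sizes $f_1,\ldots,f_s\ge2$ with $\sum(f_i-1)=f-1$. The chords can be
compensated so that the weight of each edge changes by at most the number
of its sides lying on that face.
\end{lemma}

\begin{proof}
Number the sides of the face cyclically. For $1\le j<s$, let $I_j$ be the
arc of $2\sum_{i\le j}(f_i-1)+1$ sides beginning with side $-j$. These
arcs are nested. Join the ends of $I_j$ by a chord and compensate along
$I_j$. The faces have the required sizes. Side $i$ loses
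$\sum(-1)^{i+j}$, summed over the $j$ with $i\in I_j$. These $j$ are
consecutive, so the sum is $0$ or $\pm1$.
\end{proof}

A tree with all weights at least $3$ can thus be given any faces. Such
trees do not always exist, so we need a wider class.

A \emph{staircase} is a tree with black vertices on an upper line and
white vertices on a lower line, whose edges are ordered from left to
right, each obtained from the previous one by moving one endpoint to the
next vertex of its line. Call a weighted tree \emph{good} if it is the
edge-disjoint union of a staircase and some subtrees, called
\emph{branches}, such that:
\begin{enumerate}
\item[(a)] Each edge of the staircase is designated a \emph{station} or a
\emph{link}. A link is preceded and followed by stations, which meet it
at different endpoints.
\item[(b)] Each branch is assigned to a station, and meets the rest of
the tree only in one endpoint $v$ of that station. Its edges have weight
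at least $7$, with one exception: if only one of them contains $v$, that
edge is called its \emph{stalk} and may have any positive weight.
\item[(c)] A station with $i$ branches has weight at least $7(i+1)$.
\end{enumerate}

\begin{lemma}\label{sweep}
If there is a good tree with black degrees $A$ and white degrees $B$,
then every datum $(A\mid B\mid C)$ of genus zero is realizable.
\end{lemma}

\begin{proof}
Draw the branches at black vertices above the staircase and those at
white vertices below it, in the order of their stations. We move two
pointers from left to right around the tree, one along the top, stopping
at black corners, and one along the bottom, stopping at white corners.
They start at the ends of the first edge, and at each step one of them
advances by two sides. At a station they go round its branches, one
branch at a time. They then pass to the next station. This takes one
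step, or two if a link intervenes. In the latter case we order the two
steps so that the pointers never stand at the two ends of the link.

After $j$ steps, $0\le j\le N-2$, the pointers have $2j+1$ sides to their
left. Chords joining the pointers at different times do not cross. The
chords at the times in
\[
J=\{(e_1-1)+\cdots+(e_i-1):1\le i<t\}
\]
would give the required faces. Draw these chords, except that among the
times in $J$ strictly inside the passage round a given branch we use only
the first and the last. Give each chord weight $2$, and compensate it
along the path in the tree between its ends.

Such a path is of one of three kinds. It is a single station; or a
station, a link and a station; or a station followed by a path in one of
its branches. Links and stalks occur only in second place, so their
weights do not decrease. Any other edge of a branch loses at most $4$. A
station with $i$ branches lies on at most $(i+1)+2+2i$ of the paths, so
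it loses at most $6(i+1)$. Hence all weights stay positive.

Finally we subdivide, by Lemma~\ref{split}, the face between the first
and last chords within each branch. Its boundary consists of these two
chords and of edges of the branch other than the stalk. The two chords
lose at most $1$ each, and the other edges at most $2$ more, so the
weights are still positive.
\end{proof}

We turn to the proof of Theorem~\ref{sparse}. It uses the
\emph{stitching} operation of \cite{PZ}. Let two disjoint weighted trees
contain edges $ab$ and $a'b'$ of weights $w<w'$, with $a,a'$ black.
Replacing these edges by a path $a,b',a',b$ with weights $w,w'-w,w$ gives
a single tree with the same degrees.

\begin{proof}
Regard the parts of $A$ and $B$ as black and white vertices. Consider
trees on some of these vertices with all weights at least $7$. Such a
tree is a \emph{block} if each vertex has its prescribed degree. It is a
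\emph{twig} if this holds except at one vertex, its root, whose degree
falls short by some $\delta$ with $1\le\delta\le6$. A single part of size
at most $6$ is a twig. A twig can be attached to a vertex of the colour
opposite to its root by a stalk of weight $\delta$.

Any non-empty set of parts whose black and white sums differ by at most
$6$ contains a block or a twig. To see this, we may assume that all its
parts are at least $7$. Start with one vertex. As long as the deficient
vertex lacks at least $7$, there is an unused vertex of the other colour.
Join the two by an edge which completes the degree of one of them, and
continue. By removing blocks repeatedly we deduce two facts. A set whose
two sums differ by $1,\ldots,6$ contains a twig. A set with equal sums
which contains no twig is a disjoint union of blocks.

Suppose first that there is no twig at all, and divide the vertices into
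as few blocks as possible. If two different blocks had edges of weights
$w<w'$, stitching would produce a single block if $w'-w\ge7$, and
otherwise two twigs on deleting the middle edge. So if there were more
than one block, all edges would have the same weight, and this would
divide every part. Hence there is one block, and Lemma~\ref{split}
finishes the proof.

Now let $T$ be a twig. Its complement also contains a twig, so we may
assume that the parts of $T$ have sum at most $n$. The parts of either
colour outside $T$ then have sum at least $n/2-3$. Call a part
\emph{small} if it is less than $40$.

We grow a good tree from left to right. At each stage there is a current
station $ab$ whose weight is not yet fixed. Every vertex in use has its
full degree, except that $a$ and $b$ lack $\alpha$ and $\beta$. When the
staircase needs a new vertex, we take the largest unused part of the
required colour. We begin with two new vertices and attach $T$ to one of
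them. Each stage runs as follows, with $\alpha,\beta$ updated after every
attachment.
\begin{enumerate}
\item Attach $\lfloor\min(\alpha,\beta)/200\rfloor$ unused small parts to
$a$ or $b$ as leaves, or all that remain if there are fewer.
\item If $\alpha=\beta$, attach one more small part or, failing that, a
twig of unused parts. If neither exists, give $ab$ weight $\alpha$ and
stop.
\item Now $\alpha\ne\beta$; say $\alpha<\beta$, the other case being
symmetric. Give $ab$ weight $\alpha$ and take a new black vertex $a'$.
Put $L=200$ if unused small parts remain, and $L=20$ otherwise. If
$\beta-\alpha\ge L$, the next station is $a'b$. If not, make $a'b$ a link
of weight $\beta-\alpha$, take a new white vertex $b'$, and let $a'b'$ be
the next station.
\end{enumerate}

We check by induction that the new vertices exist and are at least $2L$,
so that the next stage begins with $\alpha,\beta\ge L$. If no small parts
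remain, they exist because $|A|=|B|$, and they are at least $40$. Suppose
small parts remain. Then each stage so far began with
$w=\min(\alpha,\beta)\ge200$ and used at least $w/400$ small parts. So
the stations have total weight at most $400N$. The links and stalks have
total weight at most $240N$. When a vertex of some colour is needed, all
the used vertices of that colour have full degree. The unused ones
therefore have sum at least $n/2-3-640N\ge4000N$, and one of them is at
least $4000$. This bound also holds for the first two vertices.

Next we check (c). Suppose a stage begins with $w\ge200$, and let
$j=\lfloor w/200\rfloor$. Its station gets at most $j+2$ branches,
including $T$, and has weight at least $200j-40(j+1)\ge7(j+3)$. If
$20\le w<200$, no small parts remain, and the station gets at most one
branch and has weight at least $14$.

When the process stops we have a good tree, and the unused parts form
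blocks without small parts. Each block has a pendant edge, whose weight
is at least $40$. Stitch this edge with the stalk of $T$. This extends
the staircase to the left by a link and a station of weight at least
$34$. The new station has at most two branches, namely $T$ and the rest
of the block, so the tree is still good. After treating every block in
this way we apply Lemma~\ref{sweep}.
\end{proof}

One further construction will be needed.

\begin{lemma}\label{odd}
Let $C$ be a partition of an odd integer $r$ into an odd number $e$ of
parts, and let $A=(e,2^{(r-e)/2})$. Then $(A\mid A\mid C)$ is realizable.
\end{lemma}

\begin{proof}
Cut $\R/2r\Z$ at even integers into arcs whose lengths are twice the
parts of $C$. The antipodes of the cut points are odd, so the cut points
and their antipodes divide the circle into $e$ antipodal pairs of
segments. Form a graph $G$, possibly with loops, whose vertices are the
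arcs. Each pair gives an edge joining the arcs which contain its two
segments, with weight equal to their common length.

The edges are cyclically ordered, and consecutive edges share a vertex.
So $G$ is connected, and any $e-1$ of its edges also span a connected
graph. As $G$ has $e$ vertices and $e$ edges, it has a unique cycle, and
all other edges are pendant. The cycle is odd, since otherwise $G$ would
be bipartite and $C$ would split into two halves of equal sum. Draw $G$
in the plane with equally many pendant edges inside and outside the
cycle. Both faces then have boundary length $e$.

In the dual graph, replace each edge by a path whose length is the
corresponding weight. The result has $r$ edges, two vertices of degree
$e$, and all other vertices of degree $2$. Its faces have boundary
lengths twice the parts of $C$, so it is bipartite. As $r$ is odd, the
two vertices of degree $e$ have different colours.
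\end{proof}

\bigskip

\section{Genus zero, II: sums of primes}

We now look for the pieces required by Theorem~\ref{glue}. A short
argument disposes of large genus. In bounded genus we then use, with one
easy exception, pieces of cost zero, exactly as we must in genus zero.

We argue by contradiction, with a sequence of non-realizable data
$(A\mid B\mid C)$ whose degrees $n$ tend to infinity. The notation
$o(\cdot)$ and the word ``bounded'' refer to this sequence, and we pass
to subsequences freely. We may assume that, for every $i$, the
multiplicity of $i$ in each partition, divided by $n$, converges. If the
limit is positive we call $i$ \emph{abundant} in that partition. Let
$a,b,c$ be the least abundant parts of $A,B,C$, with the value $\infty$
when there is none. Then $\ell(A)\le n/a+o(n)$, and similarly for $B$
and $C$, so
\begin{equation}\label{hyp}
2g\ge\Bigl(1-\frac1a-\frac1b-\frac1c\Bigr)n-o(n).
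\end{equation}

Given a fixed modulus $m$, a \emph{suitable prime} is a prime
$p\equiv1\pmod m$ with $\eps n<n-p<2\eps n$ which is not a part of the
datum. Here $0<\eps<1/4$ is fixed, and is so small that each of the
finitely many abundant parts we use occurs at least $3\eps n$ times. At
most three parts exceed $n/2$, so suitable primes exist by the prime
number theorem for progressions.

\begin{prop}\label{large}
There is a constant $g_0$ such that every datum of genus at least $g_0$
is realizable.
\end{prop}

\begin{proof}
Otherwise there is a sequence as above with $g\to\infty$, and we may
assume $a\le b\le c$. Let $p$ be suitable and $r=n-p$. We find pieces of
total degree $r$ and cost at most $g$, contradicting Theorem~\ref{glue}.
The piece $(\ul1\mid\ul1\mid\ul1)$ has cost $2$ and can be used any
number of times. If $1/a+1/b+1/c<1$ and $\eps$ is small, then $r$ copies
of it suffice, by (\ref{hyp}). In the other cases it is enough to reach
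degree $r-O(1)$ at bounded cost.

If $a=1$, use $(1^r\mid\ul r\mid\ul r)$. If $a=b=2$, use the dihedral
piece $(2^k\mid2^k\mid\ul k,\ul k)$ with $k=\lfloor r/2\rfloor$. Both
have cost $1$. If $(a,b,c)=(2,3,c)$ with $3\le c\le5$, use copies of the
Galois cover of the sphere by itself with these ramification indices.
With one part declared free, each has cost $0$. There remain $(3,3,3)$,
$(2,4,4)$ and $(2,3,6)$. Here there is a cyclic cover of degree $c$ and
genus one with these indices. An unramified cover of it of degree
$\lfloor r/c\rfloor$, with one part declared free, has cost $1$.
\end{proof}

Indivisibility enters through the following lemma.

\begin{lemma}\label{select}
Let the entries of a finite list of integers carry non-negative weights
of total $W$. Let $d\ge1$ and $M\ge4d^2$. Suppose that for each prime
$q\mid d$ at least $M$ entries are not divisible by $q$. Then every
residue modulo $d$ is a sum of at most $d^2$ entries, each of weight at
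most $2W/M$.
\end{lemma}

\begin{proof}
For each $q$, at least $M/2\ge2d^2$ entries are prime to $q$ and have
weight at most $2W/M$. Taking the primes $q\mid d$ in turn, choose $d$
such entries which have not been chosen before and lie in one class $u_q$
modulo $d$. The $u_q$ generate $\Z/d\Z$, so every residue is
$\sum k_qu_q$ with $0\le k_q<d$.
\end{proof}

We also use Vinogradov's theorem in the following form: \emph{for fixed
even $m$, every large $N\equiv3\pmod m$ is a sum of three primes
congruent to $1$ modulo $m$, each at least $N/4$.} The theorem for
progressions is in \cite{Ay}. With the restriction on size, it is a
special case of the unconditional results of \cite{GT} on linear
equations in primes lying in a convex body.

We can now establish Theorem~\ref{main}.

\begin{proof}
If the theorem is false, there is a sequence of non-realizable data in
which two partitions are $K$-indivisible with $K\to\infty$. We call these
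two partitions indivisible. By Proposition~\ref{large} the genus is
bounded, so $1/a+1/b+1/c\ge1$ by (\ref{hyp}). In each of three cases we
show that the datum is realizable after all.

\medskip
\noindent\emph{Case 1: $1$ is abundant in some partition.}
Say this is $C$. One of the other two, say $A$, is indivisible.

Suppose $A$ or $B$ has an abundant part $d$. A part $e$ of $A$ gives a
piece $(e\mid\ul e\mid1^e)$ of cost $0$, and a part $e$ of $B$ gives
$(\ul e\mid e\mid1^e)$. Apply Lemma~\ref{select}, weighting each part by
its size. It gives parts of $A$ whose sum is $o(n)$ and is congruent to
$n-1$ modulo $d$. Take a suitable prime $p\equiv1\pmod d$, and add copies
of $d$ until the sum is $n-p$. The corresponding pieces fit, and
Theorem~\ref{glue} applies.

Otherwise $\ell(A)+\ell(B)=o(n)$. If $g=0$ we apply Theorem~\ref{sparse}.
If $g\ge1$ we use the piece $(\ul r\mid\ul r\mid1^r)$, where $n-r$ is a
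suitable prime.

\medskip
\noindent\emph{Case 2: $a,b,c\ge2$, and both indivisible partitions have
abundant parts.}
Say these are $A$ and $B$. Put $\theta=1-1/a-1/b$, so that
$0\le\theta\le1/c$. Define the \emph{curvature} of a part $e$ of $A$, $B$
or $C$ to be
\[
1-e/a,\qquad 1-e/b,\qquad 1-\theta e
\]
respectively. By (\ref{RH}) the total curvature is $2-2g$. Let $P\le3n$
be the number of parts of positive curvature. The absolute values of the
curvatures add up to at most $2P+2g$. A part of $A$ not divisible by $a$
contributes at least $1/a$ to this sum, so $P\to\infty$.

Call a triple of submultisets $A_0,B_0,C_0$ of $A,B,C$ a \emph{seed} if
its parts have sum $o(n)$, if
\[
|A_0|\equiv1\pmod a,\qquad |B_0|\equiv1\pmod b,
\]
and if its total curvature $\kappa$ is bounded, with $\kappa\ge2$ when
$\theta>0$ and $\kappa=1$ when $\theta=0$. We claim that any fixed number
of disjoint seeds can be found.

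First apply Lemma~\ref{select} repeatedly, with the absolute curvatures
as weights. For each seed this gives boundedly many parts of $A$ and $B$
satisfying the congruences. They have curvature $o(P)$, and hence size
$o(P)$. It remains to adjust $\kappa$.

If $\theta>0$, the parts of positive curvature have bounded size. So some
such part occurs in one of the partitions at least $\delta P$ times, for
a fixed $\delta>0$. Add it to each seed in batches of $ab$ copies until
$\kappa\ge2$. This takes $o(P)$ copies and preserves the congruences.

If $\theta=0$, then $a=b=2$, and we may start with a single odd part in
each of $A_0$ and $B_0$. Then $\kappa$ is an integer, at most $1$. The
parts of positive curvature are of three kinds: the parts $1$ of $A$, the
parts $1$ of $B$, and all the parts of $C$. One kind has at least $P/3$
members. Accordingly we add pairs of $1$'s, or the smallest unused parts
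of $C$ one at a time, until $\kappa=1$. Each addition raises $\kappa$
by $1$, so $o(P)$ additions suffice. The smallest $o(\ell(C))$ parts of
$C$ have sum $o(n)$, so the claim follows.

Now let $r\equiv1\pmod{ab}$ be a prime which is at least a fixed positive
multiple of $n$. We extend a seed to a piece of degree $r$ and cost $0$.
Complete $A_0$ and $B_0$ to partitions $A'$ and $B'$ of $r$ by copies of
$a$ and $b$. The definition of curvature gives
\[
j:=r+1-\ell(A')-\ell(B')-\ell(C_0)=\theta(r-|C_0|)+1-\kappa .
\]
If $\theta=0$ then $j=0$. If $\theta>0$ then $c$ is finite, $j\ge0$, and
$cj<r-|C_0|$. In both cases we can complete $C_0$ to a partition $C'$ of
$r$ by $j$ copies of $c$ and one free part. The triple
$(A'\mid B'\mid C')$ has $r+2$ parts, so it is realizable by
Corollary~\ref{prime}.

Put $m=2ab$ and take a suitable prime $p\equiv1\pmod m$. Choose $t$ with
$3\le t\le m+2$ and $t\equiv n-p\pmod m$. Choose $t-3$ primes congruent
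to $1$ modulo $m$ and asymptotic to $(n-p)/t$, and apply Vinogradov's
theorem to what remains of $n-p$. This gives
\[
n=p+r_1+\cdots+r_t,
\]
with each $r_i$ a prime of the kind just considered. Extend $t$ disjoint
seeds to pieces of these degrees. They fit, by the choice of $\eps$, and
Theorem~\ref{glue} applies.

\medskip
\noindent\emph{Case 3: $a,b,c\ge2$, and an indivisible partition has no
abundant part.}
Say this is $C$. Then $a=b=2$, and we may assume that $A$ is the other
indivisible partition. Define curvature and $P$ as in Case~2, with
$\theta=0$. As there, $P\to\infty$, and we can choose any fixed number of
odd parts of $A$ of size $o(P)$. We describe our pieces by plane graphs,
with black vertices for $A$, white vertices for $B$ and faces for $C$.

For such an odd part $e$, a \emph{cap} consists of a black vertex $v$
with $e-1$ of its $e$ edges filled in. This is done in one of three ways,
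according to which kind of part of positive curvature has at least $P/3$
members. We attach to $v$ either $e-1$ paths of length $2$, ending in
black leaves; or $e-1$ white leaves; or $(e-1)/2$ cycles, which bound
faces whose sizes are the smallest unused parts of $C$. All other
vertices have degree $2$. A cap has an even number of edges, and this
number is $o(n)$.

Join the vertices $v$ of two caps by a path of even length, and declare
the outer face free. This gives a piece of cost $0$ of any even degree
between $o(n)$ and $2\eps n$. If $n$ is odd, we take the degree to be
$n-p$ for a suitable prime $p$, and Theorem~\ref{glue} applies.

If $n$ is even, we first set aside a piece of cost $0$ and odd degree
$o(n)$, and then conclude in the same way. If $B$ has a part $1$, join a
cap by one edge to a white leaf, and declare the outer face free. Suppose
$B$ has no part $1$. Then either $A$ has a part $1$ or $P=\ell(C)$, and
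in both cases $A$ has an odd part $e=o(\ell(C))$. Since $C$ is
indivisible, it has an odd part of size $o(n)$. Add to this part $e-1$
parts of equal parity from among the $2e$ smallest other parts of $C$. We
obtain $e$ parts whose sum is odd and $o(n)$. Lemma~\ref{odd} gives the
required piece, in which the part $e$ of the second partition is declared
free.
\end{proof}

Corollary~\ref{most} follows by counting.

\begin{proof}
The number of partitions of $n$ is
$\mathcal P(n)=\exp((\gamma+o(1))\sqrt n)$, where $\gamma=\pi\sqrt{2/3}$.
A partition of $n$ which is not $K$-indivisible is determined by an
integer $d\le n$, fewer than $K$ parts, and a partition of an integer at
most $n/2$. By Theorem~\ref{main}, the number of non-realizable data of
degree $n$ is therefore at most
\[
n^{O(1)}\mathcal P(\lfloor n/2\rfloor)^2\,\mathcal P(n)
=\exp\bigl((1+\sqrt2+o(1))\gamma\sqrt n\bigr).
\]
Partitions of $n$ with $l$ parts correspond to partitions of $n-l$ with
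at most $l$ parts. For $l=n/3+O(1)$ there are at least
$\mathcal P(n-l)-n\mathcal P(n-2l)$ of these. Hence there are at least
$\exp((\sqrt6+o(1))\gamma\sqrt n)$ data of genus zero. Finally,
$\gamma(\sqrt6-1-\sqrt2)>1/12$.
\end{proof}

\bigskip

\section{Class squares}

We use one result of Larsen and Shalev, a case of
\cite[Corollary 1.11]{LS2}: \emph{there is $N_0$ such that
$(\sigma^{\Sn})^2=\An$ whenever $n\ge N_0$ and all cycles of
$\sigma\in\Sn$ have length at least $5$.} Together with
Proposition~\ref{large}, it yields Theorem~\ref{squares}.

\begin{proof}
Put $c_0=\max(N_0,g_0)$, and let $a_1\ge a_2\ge\cdots$ be the cycle
lengths of $\sigma$. By hypothesis
\begin{equation}\label{excess}
\sum_i(a_i-4)=n-4\,\cyc(\sigma)\ge4c_0 .
\end{equation}
Let $\pi\in\An$ move $m$ points. It suffices to find a $\sigma$-invariant
set $\Omega$ with $|\Omega|\ge m$ such that a conjugate of $\pi$
supported in $\Omega$ is a product of two conjugates of
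$\sigma|_\Omega$. Indeed, outside $\Omega$ we can use $\sigma$ and
$\sigma^{-1}$.

By (\ref{excess}), the cycles of length at least $5$ cover at least $N_0$
points. If they cover at least $m$ points, we take $\Omega$ to be their
union and apply the result just quoted.

Otherwise let $k$ be minimal with $a_1+\cdots+a_k\ge m$, and let $\Omega$
be the union of the first $k$ cycles. Then $a_k\le4$, so (\ref{excess})
gives
\[
m>a_1+\cdots+a_{k-1}\ge4(k-1)+4c_0 .
\]
Regarded as a permutation of $\Omega$, $\pi$ is even and has at most
$|\Omega|-m/2$ cycles. Its cycle type and two copies of that of
$\sigma|_\Omega$ thus form a datum whose genus satisfies
$2g-2\ge m/2-2k>2c_0-2$. By Proposition~\ref{large} this datum is
realizable.
\end{proof}

Lastly we deduce Corollary~\ref{size}.

\begin{proof}
At most $\binom{n-1}{k-1}n!/k!\le2^nn!/k!$ permutations have exactly $k$
cycles. For $k>n/4-c_0$ this is at most $(n!)^{3/4+o(1)}$. So for large
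$n$ the elements of $\mathcal C$ have at most $n/4-c_0$ cycles. If
$\mathcal C$ is a conjugacy class of $\Sn$, Theorem~\ref{squares}
applies. If it is not, we use the theorem of Larsen and Tiep
\cite[Theorem 3]{LT} that, for large $n$, the square of every such class
of $\An$ contains $\An\setminus\{1\}$.
\end{proof}

\end{document}
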